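\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\cH{\mathcal{H}}
\def\eps{\varepsilon}
\def\bpi{\boldsymbol{\pi}}

\title[Hecke algebras over their parabolic subalgebras]{Hecke algebras over their parabolic subalgebras, and the cubic Hecke algebra on 6 and 7 strands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the generic Hecke algebra of every complex reflection group is free over each of its parabolic subalgebras, as conjectured by Malle and Rouquier, and that it has a Mackey decomposition. We also prove the parabolic trace conjecture of Brou\'e, Malle and Michel, and the freeness of the cocenter. The proofs use no classification and rest on a basis made of straight segments. This basis also exists for infinite groups in nonpositive curvature, and it shows that the cubic Hecke algebras on 6 and 7 strands are free.
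\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma_n$ be the quotient of the braid group $B_n$ by the relations $s_i^3=1$. Coxeter \cite{Cox} showed that it is finite exactly when $n\leq5$, and $\Gamma_3,\Gamma_4,\Gamma_5$ are the complex reflection groups $G_4,G_{25},G_{32}$. The cubic Hecke algebra $A_n$ is the quotient of $\Z[a,b,c,c^{-1}]B_n$ by the relations $s_i^3=as_i^2+bs_i+c$. By decomposing $A_5$ as an $A_4$-bimodule, Marin \cite{Ma} proved that it is free of rank $|G_{32}|$, and even free over $A_4$ with a basis of braids. This settled for $G_{32}$ the conjecture of Brou\'e, Malle and Rouquier \cite{BMR} that the generic Hecke algebra of a complex reflection group $W$ is free of rank $|W|$.

That conjecture has since been verified for all groups, case by case (see \cite[\S2.2]{CCPP}). Recently Chavli, Chlouveraki, Pfeiffer and Psaromiligkos \cite{CCPP} completed, by computer, the proof of the conjecture of Brou\'e, Malle and Michel \cite{BMM} that this algebra has a canonical symmetrizing trace. The parabolic forms of both conjectures have remained open. Freeness over every parabolic subalgebra was conjectured by Malle and Rouquier \cite[Conjecture 2.1]{MR}. The cases recorded in \cite[\S2.3]{CCPP} are
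\begin{itemize}
\item the real reflection groups,
\item some of the exceptional groups of rank $2$, starting with \cite{CC},
\item particular pairs, such as $G_{25}\subset G_{32}$, $G_{33}\subset G_{34}$ and $G(de,e,n-1)\subset G(de,e,n)$.
\end{itemize}
The compatibility of the trace with parabolic subalgebras, conjectured in \cite[\S2.1]{BMM}, is recorded there for the real groups, the infinite series and ten exceptional groups of rank $2$. We prove both conjectures, and more. Precise definitions are given in sections \ref{sprelim} and \ref{strace}.

\begin{theorem}\label{main}
Let $W$ be a complex reflection group and $H$ its generic Hecke algebra, over the ring $R$. Let $P,Q$ be parabolic subgroups of $W$ and $H_P,H_Q$ their Hecke algebras over $R$.
\begin{enumerate}
\item $H$ is free of rank $[W:P]$ as a left $H_P$-module and as a right $H_P$-module. On each side it has a basis of braids which contains $1$ and maps to a system of coset representatives.
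\item As an $(H_P,H_Q)$-bimodule,
$$H\simeq\bigoplus_{w\in P\backslash W/Q}H_P\otimes_{H_{P\cap wQw^{-1}}}H_Q .$$
\item The canonical trace of $H$ restricts to the canonical trace of $H_P$.
\item $H/[H,H]$ is a free $R$-module, with a basis of braids indexed by the conjugacy classes of $W$. The center of $H$ is free of the same rank, and commutes with every extension of scalars.
\end{enumerate}
\end{theorem}

Part (2) is classical for Coxeter groups. For $G(d,1,n)$ it is due to Kuwabara, Miyachi and Wada \cite{KMW}, who conjectured the analogue for the category $\mathcal O$ of every $W$. Part (4) is known for Coxeter groups \cite[\S8.2]{GP} and for $G(d,1,n)$ \cite{HS}, and bases of the center were computed for eight groups of rank $2$ in \cite{CP}. We do not assume the freeness of $H$ or the existence of its canonical trace, so these two known theorems receive case-free proofs on the way.

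Everything follows from one result, which is not limited to finite groups. It concerns the Hecke algebras of orbifolds introduced by Etingof \cite{E1}.

\begin{theorem}\label{maingeo}
Let $M$ be a complete simply connected Hermitian manifold of nonpositive sectional curvature, and $G$ a discrete group of holomorphic isometries of $M$ with finitely many orbits of mirrors. Then the generic Hecke algebra of $(M,G)$ is a free $R$-module. For generic $x,y\in M$, a basis is given by the geodesic segments $[x,gy]$, $g\in G$.
\end{theorem}

Etingof proved that these algebras are flat over formal power series, and we use his theorem for linear independence. The new point is that the segments span, without any completion. This was known for special families, such as polygonal Fuchsian groups \cite{ER}. Combined with the Deligne--Mostow uniformization, the method goes beyond Coxeter's range.

\begin{theorem}\label{maincubic}
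For $n=6$ and $n=7$, the algebra $A_n$ is a free $\Z[a,b,c,c^{-1}]$-module. It has a basis of braids which maps bijectively onto the infinite group $\Gamma_n$.
\end{theorem}

The idea is as follows. When a segment sweeps across a mirror, the Hecke relation says that it changes by a unit, up to paths which have a corner on the mirror. Such paths can be shortened, and this permits an induction. The bookkeeping is modelled on the Stokes filtrations of irregular differential equations. Geodesic segments were used to produce generators of braid-like groups by Allcock and Basak \cite{AB}, and orbifold Hecke algebras with formal parameters are described by Floer theory in \cite{HKTY}. Our basis of the cocenter adapts the use of eigenspaces by He and Nie \cite{HN} for Coxeter groups.

Section \ref{sprelim} fixes the notation. Theorem \ref{maingeo} is proved in section \ref{sbasis}, except for a local lemma whose proof is deferred to section \ref{scrucial}. Sections \ref{smackey}, \ref{strace} and \ref{scocenter} prove theorem \ref{main}, and section \ref{scubic} proves theorem \ref{maincubic}.

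\subsection{Perspectives}
One would like to know that $A_n$ is free for every $n$. We do not prove this, and we leave $n\geq8$ open. In that range $\Gamma_n$ modulo the full twist is no longer described by the uniformization of section \ref{scubic}, and we have not constructed a nonpositively curved space to replace it.

\subsection{Applications}
Theorem \ref{main} (2) gives the Mackey formula for the restriction of an induced module, over any ring and for any values of the parameters. For instance $A_5$ is a \emph{direct} sum of thirteen $A_4$-bimodules, one for each double coset of $G_{25}$ in $G_{32}$. Part (4) says that a trace on $H$ is determined by its values on one braid per conjugacy class of $W$, and that these values can be prescribed freely. So $H$ has class polynomials and a character table, as Iwahori--Hecke algebras do.

\section{Preliminaries and notations}\label{sprelim}

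Let $M$ be a connected complex manifold and $G$ a discrete group acting faithfully, properly and holomorphically on $M$. A \emph{mirror} is a component $L$ of codimension $1$ of the fixed locus of an element of $G$. Its pointwise stabilizer is cyclic of some order $e_L$, generated by the element $s_L$ which acts on the normal direction by $\exp(2\pi i/e_L)$. We assume that there are finitely many orbits of mirrors. We put $R=\Z[a_{L,j},a_{L,0}^{-1}]$, where the indeterminates $a_{L,j}$, $0\leq j<e_L$, depend only on the orbit of $L$.

Let $M^\circ$ be the set of points with trivial stabilizer. The elements of $B=\pi_1(M^\circ/G,x_0)$ are called \emph{braids}, and $B$ maps onto $G$. A \emph{braided reflection} around $L$ is a conjugate of the loop given by an arc of angle $+2\pi/e_L$ in a small disc transverse to $L$ at a generic point. The generic Hecke algebra $H$ is the quotient of $RB$ by the relations
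\begin{equation}\label{hecke}
\sigma^{e_L}=\sum_{j=0}^{e_L-1}a_{L,j}\sigma^j ,
\end{equation}
for all $L$ and all braided reflections $\sigma$ around $L$. Our results extend by base change to the larger ring of \cite{BMR}, which is generated by the roots of \eqref{hecke} and their inverses.

We need to move base points. For $x,y\in M^\circ$, let $\cH(x,y)$ be the $R$-module generated by the homotopy classes of paths from $x$ to $y$ in $M^\circ/G$, subject to \eqref{hecke} multiplied on both sides by arbitrary paths. We always lift paths to $M^\circ$, and take them piecewise smooth. Thus $\cH(x,y)$ is spanned by the paths from $x$ to the points of $Gy$, and a path is identified with its translates. The product $\gamma\gamma'$ follows $\gamma$, then the appropriate translate of $\gamma'$. Since paths are invertible, each $\cH(x,y)$ is isomorphic to $H=\cH(x_0,x_0)$. As $x$ varies these modules form a local system, and we identify them when $x$ stays in a small ball of $M^\circ$.

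\begin{lemma}\label{indep}
If $M$ is simply connected and $H^2(M,\C)=0$, then braids with distinct images in $G$ are linearly independent in $H$.
\end{lemma}
\begin{proof}
Embed $R$ in a power series ring $\C[[\mathbf t]]$ by taking $\exp(2\pi ij/e_L+t_{L,j})$, $0\leq j<e_L$, for the roots of \eqref{hecke}. Etingof's theorem states that, under our assumptions, the $\mathbf t$-adically completed Hecke algebra is a flat deformation of $\C G$. That is, it is isomorphic to $\C G[[\mathbf t]]$ as a module, by a map which is the identity modulo $\mathbf t$. See \cite[Theorem 3.7]{E1}, its extension there to discrete groups, and \cite[Theorem 2.9]{E2}. The part of lowest degree in $\mathbf t$ of a nontrivial relation between our braids would be a nontrivial relation between distinct elements of $G$.
\end{proof}

A complex reflection group is the case where $M$ is a Hermitian vector space $V$ and $G=W$ is a finite subgroup of $U(V)$ generated by reflections. Its parabolic subgroups are the stabilizers $W_p$, $p\in V$. By \cite{St}, $W_p$ is generated by the reflections whose mirrors contain $p$, so $V^\circ$ is the complement of the mirrors.

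Let $\cH_p$ denote the modules above for $(V,W_p)$, with the parameters inherited from $W$. Let $D_p$ be a small ball centered at $p$, meeting only the mirrors through $p$, and put $D_p^\circ=D_p\cap V^\circ$. The inclusion of $D_p^\circ$ in the complement of the mirrors of $W_p$ is a $W_p$-equivariant homotopy equivalence. This gives maps $\cH_p(x,y)\to\cH(x,y)$ for $x,y\in D_p^\circ$. Joining $x_0$ to $x$, we obtain the \emph{parabolic morphism} $H_P=\cH_p(x,x)\to H$ for $P=W_p$ (see \cite[\S2.D]{BMR}). The set of points with stabilizer $P$ is connected, so this morphism is well defined up to conjugation by a braid with trivial image in $W$.

\section{The algebra $H$ as an $R$-module}\label{sbasis}

In this section $(M,G)$ is as in theorem \ref{maingeo}. Two points are joined by a unique geodesic segment, which depends smoothly on them, and fixed loci are connected and totally geodesic. Let $\Theta$ be the union of the fixed loci of codimension at least $2$ and of the intersections of two distinct mirrors. It is a locally finite union of closed submanifolds of real codimension at least $4$. A point outside $M^\circ\cup\Theta$ lies on a single mirror $L$ and has stabilizer $\langle s_L\rangle$.

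Fix $y\in M^\circ$, and put $Y=Gy$ and $Y(z,r)=\{b\in Y\mid d(z,b)<r\}$, which is a finite set. We call $z$ \emph{general} if $[z,b]\subset M^\circ$ for all $b\in Y$. If $[z,b]$ meets a submanifold $N$ not containing $b$, then $z=\exp_b(\lambda\exp_b^{-1}p)$ with $p\in N$ and $\lambda\geq1$. So these $z$ form a set of Hausdorff dimension at most $\dim_{\mathbf R}N+1$. In particular, general points are dense.

Let $F_r(z,y)\subset\cH(z,y)$ be the span of the paths of length $<r$. The following statement contains theorem \ref{maingeo}.

\begin{theorem}\label{basis}
If $x$ is general, the segments $[x,b]$, $b\in Y$, form a basis of $\cH(x,y)$. Those of length $<r$ form a basis of $F_r(x,y)$.
\end{theorem}

The Hecke relations enter only through the next lemma, which is proved in section \ref{scrucial}.

\begin{lemma}\label{crucial}
Let $z\in M^\circ$ and $b\in Y$ be such that $[z,b]$ avoids $\Theta$, and let $r=d(z,b)$. Then the submodule $R\,[z',b]+F_r(z,y)$ of $\cH(z,y)$ is the same for all general $z'$ close enough to $z$.
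\end{lemma}

For a finite subset $S$ of $Y$, consider the open set
$$U_S=\{z\in M^\circ\mid d(z,b)<d(z,b')\text{ for all }b\in S,\ b'\in Y\setminus S\}.$$
Note that $z\in U_{Y(z,r)}$ for all $z\in M^\circ$ and all $r$. For general $z$, let $E_S(z)$ be the span of the $[z,b]$, $b\in S$. We say that $S$ is \emph{good} if every point of $U_S$ has a neighborhood on whose general points $E_S$ is constant. In that case $E_S$ extends to a local subsystem of $\cH(\cdot,y)$ on the whole of $U_S$. Two properties follow from the density of general points.
\begin{itemize}
\item If $S\subset S'$ are good, then $E_S\subset E_{S'}$ on $U_S\cap U_{S'}$.
\item If $S$ is good, $z\in U_S$, $b\in S$ and $[z,b]\subset M^\circ$, then $[z,b]\in E_S(z)$.
\end{itemize}

\begin{lemma}\label{short}
Let $z\in M^\circ$ and $S=Y(z,r)$. If all the subsets of $S$ are good, then $F_r(z,y)=E_S(z)$.
\end{lemma}
\begin{proof}
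For $z'$ general and close to $z$, the paths $[z,z'][z',b]$ with $b\in S$ span $E_S(z)$ and have length $<r$. Hence $E_S(z)\subset F_r(z,y)$.

Conversely, let $\gamma:[0,\ell]\to M^\circ$ be a path of unit speed from $z$ to $b\in Y$, with $\ell<r$. Put $S_t=Y(\gamma(t),r-t)$. By the triangle inequality $S_t$ is a non-increasing function of $t$, so every $S_t$ is good. The inequalities defining $S_t$ are strict. Hence $S_{t'}\supset S_t$ for $t'$ close to $t$, with equality when moreover $t'\geq t$.

Let $E_t\subset\cH(z,y)$ be $E_{S_t}(\gamma(t))$ transported back along $\gamma$. For $t'$ close to $t$ we have $\gamma(t')\in U_{S_t}\cap U_{S_{t'}}$. Therefore $E_{t'}\supset E_t$, with equality when $t'\geq t$. So $E_t$ is locally non-increasing, and $E_\ell\subset E_0=E_S(z)$. Finally $b\in S_\ell$, so $E_{S_\ell}(b)$ contains the constant path at $b$. This means that $\gamma\in E_\ell$.
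\end{proof}

\begin{proposition}\label{good}
Every finite subset $S$ of $Y$ is good.
\end{proposition}
\begin{proof}
We use induction on $|S|$, the empty set being good. Let $D\subset U_S$ be a small ball, and $Z$ the set of $z\in D$ such that $[z,b]$ meets $\Theta$ for some $b\in S$. It is closed in $D$ and has Hausdorff codimension at least $3$. So $D\setminus Z$ is connected, and it contains all the general points of $D$. It is therefore enough to show that $E_S$ is constant on the general points near a given $z\in D\setminus Z$.

For $b\in S$, put $r_b=d(z,b)$ and $S_b=Y(z,r_b)$. Since $z\in U_S$, we have $S_b\subset S\setminus\{b\}$. By the induction hypothesis and lemma \ref{short}, for general $z'$ near $z$,
$$F_{r_b}(z,y)=E_{S_b}(z)=E_{S_b}(z')\subset E_S(z').$$
Consequently
$$E_S(z')=\sum_{b\in S}\bigl(R\,[z',b]+F_{r_b}(z,y)\bigr),$$
and this does not depend on $z'$ by lemma \ref{crucial}.
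\end{proof}

\begin{proof}[Proof of theorem \ref{basis}]
By lemma \ref{short} and proposition \ref{good}, $F_r(x,y)$ is spanned by the segments of length $<r$. The union of the $F_r(x,y)$ is $\cH(x,y)$. Multiplying by fixed paths turns the segments into braids with distinct images in $G$, and these are independent by lemma \ref{indep}.
\end{proof}

In particular, the Hecke algebra of a complex reflection group $W$ is free of rank $|W|$. Until the end of section \ref{scocenter} we are in this case.

\section{The algebra $H$ as an $(H_P,H_Q)$-bimodule}\label{smackey}

The goal of this section is the following form of theorem \ref{main} (1) and (2). We write $P_w=P\cap wQw^{-1}$, and identify this group with the parabolic subgroup $w^{-1}P_ww$ of $Q$ when needed.

\begin{theorem}\label{mackey}
For each $w$ in a system of representatives of $P\backslash W/Q$, there are a braid $\beta_w$ with image $w$ and parabolic morphisms $i_w:H_{P_w}\to H_P$ and $j_w:H_{P_w}\to H_Q$ such that $i_w(h)\beta_w=\beta_wj_w(h)$ in $H$ for all $h$, and such that the map
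$$\Phi:\bigoplus_wH_P\otimes_{H_{P_w}}H_Q\longrightarrow H,\qquad h\otimes h'\longmapsto h\beta_wh'$$
is an isomorphism.
\end{theorem}
\begin{proof}
Adding a trivial summand to $V$ does not change $H$. So we may choose nonzero $p,q$ with stabilizers $P,Q$ and $|p|\neq|q|$. A mirror $\ker\alpha$ containing neither $p$ nor $wq$ meets $[p,wq]$ only if $\alpha(wq)/\alpha(p)$ is a negative real number. After multiplying $q$ by a generic scalar of modulus $1$, this never happens. A mirror containing exactly one end of the segment misses its interior. Hence every interior point of $[p,wq]$ has stabilizer $P_w$.

Fix $w$ and put $c(t)=(1-t)p+twq$. Choose $0<t_0<t_1<1$ with $p'=c(t_0)\in D_p$ and $q'=c(t_1)\in wD_q$. Let $\Delta$ be a ball centered at $0$, so small that $p'+\Delta\subset D_p$, that $q'+\Delta\subset wD_q$, and that $c([t_0,t_1])+\Delta$ meets only mirrors of $P_w$. Let $\Delta^\circ$ be the complement of these mirrors in $\Delta$. We have a $P_w$-equivariant map
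\begin{equation}\label{tube}
[t_0,t_1]\times\Delta^\circ\longrightarrow V^\circ,\qquad(t,v)\longmapsto c(t)+v .
\end{equation}
Fix $v_0\in\Delta^\circ$, and let $\kappa$ be the path $t\mapsto c(t)+v_0$ on $[t_0,t_1]$. For every loop $\gamma$ of $\Delta^\circ/P_w$ based at $v_0$, the map \eqref{tube} gives $(p'+\gamma)\kappa=\kappa(q'+\gamma)$.

Now choose $y\in D_q^\circ$ and a general $x\in D_p^\circ$, so close to $q$ and $p$ that $x-p$ and $y-q$ lie in all the balls $\Delta$. By joining $x_0$ to $x$ and to $y$, we identify $H$ with $\cH(x,y)$, on which $H_P=\cH_p(x,x)$ and $H_Q=\cH_q(y,y)$ act. Let $\beta_w$ be the product of a path from $x$ to $p'+v_0$ in $D_p^\circ$, of $\kappa$, and of a path from $q'+v_0$ to $wy$ in $wD_q^\circ$. Conjugating $\gamma\mapsto p'+\gamma$ and $\gamma\mapsto q'+\gamma$ by the first and last of these paths gives $i_w$ and $j_w$. They satisfy the required identity, so $\Phi$ is defined.

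We show that $\Phi$ is onto. Let $g=uwu'$ with $u\in P$ and $u'\in Q$. The segment $[x,gy]$ is a translate of $[u^{-1}x,wu'y]$, which has the form $c(t)+v(t)$ with $v(t)\in\Delta$. Its part over $[0,t_0]$ lies in $D_p^\circ$, and its part over $[t_1,1]$ lies in $wD_q^\circ$. By \eqref{tube}, its middle part is homotopic to the product of a path in $p'+\Delta^\circ$, of $\kappa$, and of a path in $q'+\Delta^\circ$. Hence $[x,gy]\in H_P\beta_wH_Q$, and $\Phi$ is onto by theorem \ref{basis}.

A surjection between free $R$-modules of the same finite rank is an isomorphism. If $Q=1$, the source of $\Phi$ is a sum of $[W:P]$ copies of $H_P$, so it is free of rank $|W|$ and we are done. The case $P=1$ is the same. Apply the latter case to the reflection group $P$ and its parabolic subgroup $P_w$, and extend scalars to $R$. It shows that $H_P$ is a free right $H_{P_w}$-module of rank $[P:P_w]$. So in general the summand indexed by $w$ is free over $R$ of rank $|P||Q|/|P_w|=|PwQ|$, and these ranks add up to $|W|$.
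\end{proof}

For $Q=1$ the $\beta_w$ form a basis of $H$ as a left $H_P$-module. Multiplying them on the right by the inverse of one of them gives a basis containing $1$. The right module is treated in the same way, and this proves theorem \ref{main} (1). In particular the parabolic morphisms are injective.

\section{The canonical trace}\label{strace}

Let $\bpi$ be the braid $t\mapsto e^{2\pi it}x_0$. Let $\vee$ be the involution of $R$ which inverts the roots of \eqref{hecke}: thus $a_{L,0}^\vee=a_{L,0}^{-1}$, and $a_{L,j}^\vee=-a_{L,e_L-j}/a_{L,0}$ for $j>0$. A \emph{canonical trace} is a linear form $\tau:H\to R$ such that
\begin{enumerate}
\item[(a)] the form $(h,h')\mapsto\tau(hh')$ is symmetric, with Gram determinant invertible in $R$;
\item[(b)] $\tau$ specializes to $w\mapsto\delta_{w,1}$ on $\Z W$ under $a_{L,j}\mapsto\delta_{j,0}$;
\item[(c)] $\tau(\beta^{-1})^\vee=\tau(\beta\bpi)/\tau(\bpi)$ for every braid $\beta$.
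\end{enumerate}
Since $H$ is free, there is at most one such form \cite[\S2.1]{BMM}. We construct it geometrically, in a way which makes its restrictions easy to compute. We assume $V\neq0$.

The \emph{angular length} of a path is the length of its radial projection to the unit sphere. The angular distance is denoted by $\angle$.

\begin{lemma}\label{angle}
If $x,y\in V^\circ$ are unit vectors and $0<\rho\leq\pi$, the paths of angular length $<\rho$ span $F_{2\sin(\rho/2)}(x,y)$.
\end{lemma}
\begin{proof}
Take a path of angular length $\ell$, and multiply it by positive functions equal to $1$ at both ends. This does not change its homotopy class. Unrolling the cone over the path onto a plane shows that the infimum of the resulting lengths is $2\sin(\ell/2)$ if $\ell<\pi$, and $2$ otherwise.
\end{proof}

For a unit vector $x\in V^\circ$, let $N_x=F_2(x,-x)$. It is the span of the paths of angular length $<\pi$.

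\begin{lemma}\label{top}
Let $\gamma$ be a half great circle from $x$ to $-x$ contained in $V^\circ$. Then $\cH(x,-x)$ has a basis made of $\gamma$ and of one path ending at each other point of $W(-x)$, and these other paths span $N_x$. In particular $\cH(x,-x)=R\gamma\oplus N_x$.
\end{lemma}
\begin{proof}
Take $y=-x$ and $S=Y(x,2)=Y\setminus\{-x\}$. Then $N_x=E_S(x)$ by lemma \ref{short} and proposition \ref{good}. Let $z\neq x$ be a point of $\gamma$ close to $x$. The rest of $\gamma$ is the radial projection of $[z,-x]$, so this segment lies in $V^\circ$. Take a general $z'$ close to $z$, and transport to $x$ the basis formed by the $[z',b]$, $b\in Y$. The segments with $b\in S$ span $E_S(x)$, and the remaining one becomes $\gamma$.
\end{proof}

Let $\theta_x$ be the half circle $t\mapsto e^{-i\pi t}x$, $0\leq t\leq1$. We define $\tau_x:\cH(x,x)\to R$ by
$$h\,\theta_x\equiv\tau_x(h)\,\theta_x\pmod{N_x}.$$
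For any path $\gamma$ from $x$ to $x'$, the square $e^{-i\pi t}\gamma(t')$ shows that
\begin{equation}\label{natural}
\gamma\,\theta_{x'}=\theta_x\,(-\gamma).
\end{equation}

\begin{theorem}\label{trace}
The form $\tau_x$ is the canonical trace. It does not depend on $x$, in the sense that $\tau_{x'}(\gamma^{-1}h\gamma)=\tau_x(h)$ for every path $\gamma$ from $x$ to $x'$.
\end{theorem}
\begin{proof}
By \eqref{natural}, the map $m\mapsto\gamma^{-1}m(-\gamma)$ sends $h\theta_x$ to $\gamma^{-1}h\gamma\,\theta_{x'}$. The module $N_x$ is spanned by finitely many paths of length $<2$, so this map sends $N_x$ into $N_{x'}$ when $\gamma$ is short enough. This proves the last assertion for short paths. For an arbitrary $\gamma$ on the unit sphere, it shows that the trace of the transport of $h$ to $\gamma(t)$ is locally constant in $t$, hence constant. The construction is $W$-equivariant, so taking $x'\in Wx$ shows that $\tau_x$ is invariant under conjugation by braids. Thus $\tau_x(hh')=\tau_x(h'h)$.

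We now prove nondegeneracy. Choose a generic unit vector $z$, so that the segments $[x,b]$ and $[b,-x]$, $b\in Wz$, lie in $V^\circ$, and the angles $\angle(x,b)$ are distinct. By theorem \ref{basis} these segments form bases of $\cH(x,z)$ and $\cH(z,-x)$ respectively. The product $[x,b][b',-x]$ has angular length
$$\angle(x,b)+\pi-\angle(x,b').$$
So it lies in $N_x$ if $\angle(x,b)<\angle(x,b')$. If $b=b'$ it projects to a half great circle, and generates $\cH(x,-x)/N_x$ by lemma \ref{top}. The pairing
$$\cH(x,z)\times\cH(z,-x)\longrightarrow\cH(x,-x)/N_x\simeq R$$
thus has a triangular matrix with invertible diagonal entries. For a path $\gamma$ from $x$ to $z$, its value on $(h\gamma,\gamma^{-1}h'\theta_x)$ is $\tau_x(hh')$. This proves (a).

Apply lemma \ref{top} to $\theta_x$, and multiply the basis on the right by $\theta_x^{-1}$. We get a basis of braids, one above each element of $W$. The braid above $1$ is $1$, and $\tau_x$ vanishes on the others. This proves (b). It also gives the lifting property of \cite[Conjecture 2.6]{MM}.

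Reversal of paths, extended $\vee$-semilinearly, respects the relations \eqref{hecke}, and so does the symmetry $v\mapsto-v$. Their composite is a semilinear endomorphism of $\cH(x,-x)$ which preserves $N_x$. It sends $\theta_x$ to the half circle $t\mapsto e^{i\pi t}x$, which is $\bpi\theta_x$. By the analogue of \eqref{natural} for this half circle, it sends $\beta\theta_x$ to $\beta^{-1}\bpi\theta_x$. Applying it to $\beta\theta_x\equiv\tau_x(\beta)\theta_x$ gives
$$\tau_x(\beta^{-1}\bpi)=\tau_x(\beta)^\vee\,\tau_x(\bpi).$$
Since $\tau_x(\bpi)$ is invertible by lemma \ref{top}, this is (c).
\end{proof}

\begin{proof}[Proof of theorem \ref{main} (3)]
We may assume $1\neq P\neq W$, and write $P=W_p$ with $p\neq0$. Then $P$ is a reflection group on $V'=p^\perp$. Choose $v\in V'$ outside its mirrors, with $|v|$ small compared to $|p|$, and rescale so that $x=p+v$ is a unit vector. The parabolic morphism sends a braid $\beta$ of $(V',P)$, drawn on the sphere of radius $|v|$ and based at $v$, to $p+\beta$.

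By theorem \ref{trace} applied to $(V',P)$, the kernel of the canonical trace of $H_P$ is spanned by braids $\beta$ such that $\beta\theta_v$ is homotopic to a path $\gamma$ of angular length $\ell<\pi$. We parametrize $\gamma$ by $[0,1]$ with constant speed on the sphere of radius $|v|$. Consider the points $e^{i\phi}p+v'$, where $v'\in V'$ has norm $|v|$ and lies outside the mirrors of $P$. They form a product space contained in $V^\circ$. In this space $(p+\beta)\theta_x$ is homotopic to $t\mapsto e^{-i\pi t}p+\gamma(t)$. This path lies on the unit sphere and has length
$$\sqrt{\pi^2|p|^2+\ell^2|v|^2}<\pi .$$
Hence $\tau_x(p+\beta)=0$. Both traces take the value $1$ at $1$, so they agree on $H_P$.
\end{proof}

\section{The cocenter}\label{scocenter}

We argue by induction on $\dim V$, and this requires a twisted statement. Let $g\in U(V)$ normalize $W$. In the next theorem the parameters may be specialized, and we require them to be invariant under $g$. We assume:
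\begin{equation}\label{generic}
\text{if $\lambda,\mu$ are eigenvalues of the same element of $Wg$, then $\lambda\mu\neq1$.}
\end{equation}
In particular $\pm1$ is never an eigenvalue.

A \emph{loop} is a path in $V^\circ$ from some point $x$ to $wx$, where $w\in Wg$ is called its \emph{twist}. Let $C(Wg)$ be the module generated by the loops, subject to the relations of the modules $\cH(x,gx)$, to translation by $W$, and to homotopy among loops of the same twist. The base point may move during a homotopy, and in particular it may slide along the loop.

Let $w\in Wg$. Write its distinct eigenvalues as $e^{i\phi_j}$, with $0<|\phi_1|<\dots<|\phi_k|<\pi$, and let $V_j$ be the eigenspaces. For $x=\sum x_j$ with $x_j\in V_j$, put $w^tx=\sum e^{it\phi_j}x_j$. For a mirror $L=\ker\alpha_L$, let $j(L)$ be the least index $j$ with $V_j\not\subset L$. Define
$$\Omega_w=\Bigl\{x\ \Bigm|\ |\alpha_L(x_{j(L)})|>\sum_{j>j(L)}|\alpha_L(x_j)|\text{ for all }L\Bigr\}.$$
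This open set is contained in the connected set $\Omega'$ defined by $\alpha_L(x_{j(L)})\neq0$ for all $L$. The scaling $x_j\mapsto\delta^jx_j$ preserves $\Omega_w$ for $0<\delta\leq1$, and for small $\delta$ it moves any compact subset of $\Omega'$ into $\Omega_w$. So $\Omega_w$ is nonempty and connected. For $x\in\Omega_w$ the path $t\mapsto w^tx$, $0\leq t\leq1$, is a loop. Its class $T_w\in C(Wg)$ is therefore independent of $x$, and depends only on the $W$-conjugacy class of $w$.

\begin{theorem}\label{cocenter}
The elements $T_w$, $w\in Wg$, span $C(Wg)$.
\end{theorem}
\begin{proof}
The case $V=0$ is trivial. Let $\Sigma$ be the span of the $T_w$, and assume $\Sigma\neq C(Wg)$. Let $r$ be the infimum of the angular lengths of the loops which are not in $\Sigma$.

For a mirror $L$ and $w\in Wg$, the function $\alpha_L(wx)/\alpha_L(x)$ is either nonconstant or equal to an eigenvalue of $w$. It is therefore not a negative real number for generic $x$. So for a dense set of $x$, all the segments $[x,wx]$ lie in $V^\circ$, and theorem \ref{basis} applies to $\cH(x,gx)$. The angles $\angle(x,wx)$ are bounded away from $0$ and $\pi$ by \eqref{generic}. Hence $0<r<\pi$.

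\smallskip
\emph{Step 1. Let $p$ be a unit eigenvector of $w\in Wg$, with eigenvalue $e^{i\phi}$ and $|\phi|=r$. Then every loop of twist $w$ which is uniformly close enough to $t\mapsto e^{it\phi}p$ lies in $\Sigma$.}

The coset $W_pw$ acts on $V'=p^\perp$ and satisfies our assumptions. To a loop $\beta$ of $(V',W_pw)$ we associate the loop $\iota(\beta):t\mapsto e^{it\phi}p+\delta\beta(t)$, for small $\delta>0$. On the loops with a given base point, $\iota$ is the map induced by $D_p^\circ\subset V^\circ$, followed by multiplication by a fixed path. It is also compatible with homotopies and with translation by $W_p$. So it defines a linear map $C(W_pw)\to C(Wg)$. A loop as in the statement is in the image of $\iota$, as one sees by deforming linearly its component along $\C p$ to $e^{it\phi}p$.

By induction it remains to show that $\iota(T_{w'})\in\Sigma$ for $w'\in W_pw$. This element is the loop $t\mapsto w'^t(p+\delta v)$, where $v\in\Omega_{w'|V'}$. Let $\phi_j$ and $V_j$ refer to $w'$ acting on $V$. The square of the angular length of this loop is
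$$\frac{r^2+\delta^2\sum_j\phi_j^2|v_j|^2}{1+\delta^2|v|^2}.$$
If $|\phi_1|<r$, then $V_1\subset V'$, and we can choose $v$ with $v_1$ much larger than its other components. The angular length is then $<r$, so the loop is in $\Sigma$. Otherwise $p\in V_1$, and we claim that $p+\delta v\in\Omega_{w'}$ for small $\delta$. Indeed, the inequality for a mirror not containing $p$ holds because $\delta$ is small, and the inequality for a mirror containing $p$ is one of those defining $\Omega_{w'|V'}$. So the loop is the element $T_{w'}$ of $C(Wg)$.

\smallskip
\emph{Step 2.} Take loops outside $\Sigma$ whose angular lengths tend to $r$, and move their base points slightly so that theorem \ref{basis} applies. With lemma \ref{angle} we obtain unit vectors $x_m$ and great circle arcs $c_m:[0,1]\to V^\circ$ from $x_m$ to $w_mx_m$, which are not in $\Sigma$ and whose lengths tend to $r$. After passing to a subsequence, $w_m=w$ is constant and $c_m$ converges to an arc $c$ of length $r$, from some point $p$ to $wp$.

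Fix a small $\eta>0$. Put $q_m^+=c_m(\eta)$ and $q_m^-=w^{-1}c_m(1-\eta)$, and let $q^\pm\in D_p$ be their limits. Sliding the base point, we write the loop $c_m$ as $\mu_m\nu_m$. Here $\mu_m$ goes from $q_m^-$ through $x_m$ to $q_m^+$ inside $D_p^\circ$, and $\nu_m$ is the restriction of $c_m$ to $[\eta,1-\eta]$. Move $q_m^-$ by an amount tending to $0$, so that theorem \ref{basis} applies to $\cH_p(q_m^-,q_m^+)$. Then $\mu_m$ is a linear combination of the segments $[q_m^-,uq_m^+]$, $u\in W_p$. Along a subsequence there is thus a fixed $u\in W_p$ such that the loop
$$\lambda_m=[q_m^-,uq_m^+]\,(u\nu_m),$$
of twist $w'=uw$, is not in $\Sigma$.

The angular length of $\lambda_m$ is at least $r$, and tends to $\angle(q^-,uq^+)+(1-2\eta)r$. Therefore
$$\angle(q^-,uq^+)\geq2\eta r=\angle(q^-,p)+\angle(p,uq^+).$$
So equality holds in the triangle inequality, and the arcs $w^{-1}c$ and $uc$ join at $p$ without a corner. Their other ends are $w'^{-1}p$ and $w'p$, whence $w'p+w'^{-1}p=2(\cos r)p$. By \eqref{generic}, $p$ is an eigenvector of $w'$, with eigenvalue $e^{i\phi}$ and $|\phi|=r$. It follows that $uc(t)=e^{it\phi}p$ and $q^-=e^{-i\eta\phi}p$. The radial projections of the $\lambda_m$, suitably parametrized, then converge uniformly to $t\mapsto e^{it\phi}q^-$. This contradicts step 1.
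\end{proof}

\begin{proof}[Proof of theorem \ref{main} (4)]
Take for $g$ the scalar $e^{i\eps}$ with $\eps/\pi$ irrational, so that \eqref{generic} holds. Closing up the loops with the arcs $t\mapsto e^{-i\eps t}x$ identifies $C(Wg)$ with $H/[H,H]$. This module is therefore spanned by one braid for each conjugacy class of $W$.

Since $H$ is free and specializes to $\C W$, Tits' deformation theorem \cite[\S7.4]{GP} gives $H\otimes K\simeq KW$ over an algebraic closure $K$ of the fraction field of $R$. So the dimension of $(H/[H,H])\otimes K$ is the number of conjugacy classes, and our spanning set is a basis. For any commutative $R$-algebra $R'$, the map $z\mapsto\tau(z\,\cdot)$ identifies the center of $H\otimes R'$ with $\mathrm{Hom}_R(H/[H,H],R')$. This gives the assertions about the center.
\end{proof}

\section{The algebras $A_6$ and $A_7$}\label{scubic}

Let $n\in\{6,7\}$ and $R=\Z[a,b,c,c^{-1}]$. Let $X$ be the space of polynomials $z^n+c_2z^{n-2}+\dots+c_n$ with no root of multiplicity $6$ or more. The group $\C^\times$ acts on $X$ by scaling the roots. Let $U'\subset X$ be the set of polynomials which have trivial stabilizer in $\C^\times$ and at least $n-1$ distinct roots, and let $U\subset U'$ be the subset where all roots are simple. The complement of $U'$ has codimension at least $2$ in $\C^{n-1}$. Hence $\pi_1(U)=B_n$ and $\pi_1(U/\C^\times)=B_n/\langle\bpi\rangle$, where $\bpi$ is the full twist.

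We use the uniformization theorem of Deligne and Mostow for $n$ weights equal to $1/6$. These weights satisfy the half-integrality condition, and they are parabolic for $n=6$ and hyperbolic for $n=7$. See \cite{DM,Mo}, \cite[\S\S2--3]{Lo} and \cite[\S\S5--6]{CHL}. The statement is the following.

\begin{theorem}\label{dm}
Let $M$ be the Euclidean space $\C^4$ if $n=6$, and the complex hyperbolic space of dimension $5$ if $n=7$. There are a discrete group $G$ of holomorphic isometries of $M$ and an analytic isomorphism $M/G\simeq X/\C^\times$. The map $M\to X/\C^\times$ is unramified over $U/\C^\times$, and has ramification index $3$ along $(U'\setminus U)/\C^\times$.
\end{theorem}

Let $M'\subset M$ be the preimage of $U'/\C^\times$. Its complement is analytic of codimension at least $2$, so $\pi_1(M')=\pi_2(M')=0$. For the same reason $\pi_1(M^\circ/G)=B_n/\langle\bpi\rangle$. The mirrors lie over the discriminant, they all have $e_L=3$, and the braided reflections are the images of the conjugates of $s_1$.

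\begin{proof}[Proof of theorem \ref{maincubic}]
We first find a spanning set. The central extension $B_n\to B_n/\langle\bpi\rangle$ extends to the fundamental groupoid of $M^\circ/G$. Define the modules $\cH(x,y)$ using the extended groupoid, with the cubic relation imposed on the conjugates of $s_1$. They are modules over $R[\bpi^{\pm1}]$, and $\cH(x,x)\simeq A_n$. A path now defines an element only up to a power of $\bpi$. However, the $R[\bpi^{\pm1}]$-submodule that it spans is well defined, and so is the transport of such submodules along paths.

The proofs of lemmas \ref{crucial} and \ref{short} and of proposition \ref{good} involve only these submodules and the relation \eqref{detour} below, which holds for suitable lifts. They therefore apply unchanged over $R[\bpi^{\pm1}]$. So there are braids $\beta_g\in B_n$, one above each $g\in G$, such that the $\bpi^m\beta_g$, for $m\in\Z$ and $g\in G$, span $A_n$ over $R$.

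For independence, pull back the principal $\C^\times$-bundle $U'\to U'/\C^\times$ to $M'$. The total space has $\pi_2=0$, and its fundamental group is infinite cyclic, generated by a loop in a fiber. Let $\widetilde M$ be its universal cover, and $\widetilde G$ the group of all lifts to $\widetilde M$ of the elements of $G$. Then $\widetilde M$ is simply connected with $H^2(\widetilde M,\C)=0$, and $\widetilde G$ acts faithfully and properly on it with quotient $U'$. The action is free over $U$, and has stabilizers of order $3$ over $U'\setminus U$.

It follows that the Hecke algebra of $(\widetilde M,\widetilde G)$ is $A_n$, and that $\widetilde G=\Gamma_n$. By construction, the kernel of $\widetilde G\to G$ is infinite cyclic and generated by the image of $\bpi$. So the $\bpi^m\beta_g$ map bijectively onto $\Gamma_n$, and they are linearly independent by lemma \ref{indep}.
\end{proof}

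\section{Proof of lemma \ref{crucial}}\label{scrucial}

Mirrors are totally geodesic and do not contain $z$. So the segment $[z,b]$ meets each of them at most once, and is not tangent to it. Let $p_1,\dots,p_m$ be the intersection points. None of them lies in $\Theta$.

\subsection{The relation at one mirror}
Let $p$ be one of these points and $L$ its mirror. Write $e=e_L$, $s=s_L$, $a_j=a_{L,j}$ and $\omega=\exp(2\pi i/e)$. We use geodesic normal coordinates in $T_pM=T_pL\oplus\C$. In these coordinates $L$ is defined by the vanishing of the second coordinate, and $s$ multiplies that coordinate by $\omega$. The segment is $t\mapsto t(v,\zeta)$, where $|v|^2+|\zeta|^2=1$ and $\zeta\neq0$.

Choose $\eps$ so small that the balls of radius $2\eps$ around the $p_i$ are disjoint, contain neither $z$ nor $b$, and lie in $M^\circ$ apart from their own mirror. Put $q^\pm=\pm\eps(v,\zeta)$. A homotopy class of paths with given ends in the ball minus $L$ is determined by the variation of the argument of the second coordinate. For $0\leq j\leq e$, let $\delta_j$ be the class from $q^-$ to $s^jq^+$ for which this variation is $-\pi+2\pi j/e$. Then $\delta_j=\sigma^j\delta_0$ for a braided reflection $\sigma$ based at $q^-$, and so
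\begin{equation}\label{detour}
\delta_e=a_0\delta_0+\sum_{0<j<e}a_j\delta_j .
\end{equation}

The classes $\delta_0$ and $\delta_e$ are the two ways of following the segment while avoiding $p$ by a small half circle. They have representatives of length arbitrarily close to $2\eps$.

For $0<j<e$, the class $\delta_j$ has a representative of length $<2\eps$. To see this, take the broken geodesic from $q^-$ through $p$ to $s^jq^+$. Replace its part within distance $\eps'$ of $p$ by the coordinate chord from $-\eps'(v,\zeta)$ to $\eps'(v,\omega^j\zeta)$. This chord avoids $L$, and the argument varies along it by $-\pi+2\pi j/e$, because this number lies in $(-\pi,\pi)$. As $\eps'\to0$, its length is
$$\eps'\Bigl(\sqrt{4|v|^2+|1+\omega^j|^2|\zeta|^2}+o(1)\Bigr),$$
which is less than $2\eps'$ for small $\eps'$.

\subsection{Conclusion of the proof}
Consider the $2^m$ classes of paths from $z$ to $b$ which follow $[z,b]$ and make one of the detours $\delta_0$, $\delta_e$ at each $p_i$. Let $\gamma$ and $\gamma'$ be two of them which differ at a single point, where they use $\delta_0$ and $\delta_e$ respectively. By \eqref{detour}, $\gamma'-a_0\gamma$ is a linear combination of paths which use some $\delta_j$, $0<j<e$, at that point and then continue along a translate of $\gamma$. Each of these paths saves a fixed positive length at that point, while the detours at the other points cost as little as we wish. So they lie in $F_r(z,y)$. Since $a_0$ is invertible, $R\gamma+F_r(z,y)$ is the same for all the $2^m$ classes.

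Finally, let $z'$ be general and close to $z$. The segment $[z',b]$ is $C^1$-close to $[z,b]$. Near $p_i$, its second coordinate divided by $\zeta$ is a nowhere vanishing function of $t\in[-\eps,\eps]$ which is $C^1$-close to $t\mapsto t$. The real part of this function is increasing, so its argument varies by approximately $\pi$ or $-\pi$. Away from the $p_i$ the segment $[z,b]$ lies in the open set $M^\circ$. Hence $[z,z'][z',b]$ is homotopic to one of our $2^m$ paths, and the lemma follows. \qed

\end{document}
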